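\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Gaussian width and arithmetic progressions]{Gaussian width and deviation probabilities for arithmetic progressions of every length}
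\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T_k$ be the polynomial which counts the $k$-term arithmetic progressions in a subset of $\Z_N$. We prove that, for every $k$, the set of gradients of $T_k/N$ has Gaussian width at most $\sqrt N(\log N)^{O(k)}$. This confirms a conjecture of Bhattacharya, Ganguly, Shao and Zhao. Earlier bounds had the form $N^{1-c_k}$ with $c_k\to 0$. Our bound allows weights and extends to every system of pairwise independent linear forms. It also holds in vector spaces over a fixed prime field, where the exponent of the logarithm is best possible up to a constant factor. We deduce the asymptotic log probability of both tails of the progression count in a dense random $m$ element set, for all moderate deviations above $N^{3/2}(\log N)^{O(k)}$. We also show that any random subset of $\Z_N$ becomes nearly independent along progressions after conditioning on polylogarithmically many bits.
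\end{abstract}

\maketitle

\section{Introduction}

Suppose that a random set contains unusually many, or unusually few, arithmetic progressions. A basic question is whether this must be caused by some simple pattern in the density of the set. When it is, the probability of the deviation is given by the entropy of the cheapest such pattern, and one says that the mean-field approximation holds. The theory of nonlinear large deviations, begun by Chatterjee and Dembo~\cite{CD} and developed by Eldan~\cite{E18}, Austin~\cite{Aus} and Augeri~\cite{Aug} among others, justifies this approximation for functions whose set of gradients is small. Since Eldan's work the standard measure of the size of this set has been its Gaussian width.

Let $\Omega$ be the cyclic group $\Z_N$ or the interval $[N]:=\{1,\dots,N\}$. For $f\colon\Omega\to\R$ set
\[
T_k(f)\,:=\,\sum_{x,y}f(x)f(x+y)\cdots f(x+(k-1)y)\,,
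\]
where the sum is over the pairs for which the progression lies in $\Omega$. The quantity we study is
\[
\GW(T_k/N)\,:=\,\E\max_{f\in\{0,1\}^{\Omega}}\big\langle g,\nabla T_k(f)/N\big\rangle\,,
\]
where $g$ is a standard Gaussian vector in $\R^\Omega$. Its order is easily seen to lie between $\sqrt N$ and $N$.

Bhattacharya, Ganguly, Shao and Zhao~\cite{BGSZ} showed by Fourier analysis that the order is $\sqrt{N\log N}$ when $k=3$. They proved the upper bound $O(N^{3/4}(\log N)^{1/4})$ for $k=4$ and $O(N^{1-1/(2k-2)})$ in general, and they conjectured~\cite[Conjecture 4.2]{BGSZ} that the truth is $\sqrt N(\log N)^{O(1)}$ for every fixed $k$. Bri\"et and Gopi~\cite{BG} improved the general bound to
\[
O\Big(N^{1-\frac{1}{2\lceil (k-1)/2\rceil}}\sqrt{\log N}\Big)\,.
\]
Their argument applies to arbitrary hypergraphs of bounded codegree, a setting which is closely tied to the problem of proving lower bounds for locally decodable codes~\cite{BDG}. There has been further progress on the neighbouring problem of Szemer\'edi's theorem with random differences, by Bri\"et and Castro-Silva~\cite{BC} and by Dahia~\cite{Dah}. In all of these results the saving in the exponent tends to zero as $k$ grows.

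We prove the conjecture for progressions of every length.

\begin{theorem}\label{thm:gw}
Let $k\ge3$ and $N\ge 2$, and let $\Omega$ be $\Z_N$ or $[N]$. Then
\[
\GW(T_k/N)\,=\,O_k\big(\sqrt N\,(\log N)^{5(k-2)/2}\big)\,.
\]
\end{theorem}

Our proof is by induction, and for this we need a statement with weights. Let us call a real matrix \emph{normalised} if each of its rows has Euclidean norm at most $1$.

\begin{theorem}\label{thm:main}
Let $q\ge1$ and let $a_1,\dots,a_q,b_1,\dots,b_q$ be integers with every $b_j\ne0$. There is a constant $C$ such that, for all $M\ge2$ and every normalised $M\times M$ matrix $W$,
\[
\E\max_{f_1,\dots,f_q\colon\Z\to[-1,1]}\ \sum_{x,y\in[M]}g(x)\,W(x,y)\prod_{j=1}^qf_j(a_jx+b_jy)\ \le\ CM(\log M)^{5(q-1)/2}\,,
\]
where the $g(x)$ are independent standard Gaussians, or independent uniform signs.
\end{theorem}

Theorem~\ref{thm:gw} is a special case. Indeed,
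\[
\langle g,\nabla T_k(f)\rangle\,=\,\sum_{i=0}^{k-1}\sum_{x,y}g(x)\prod_{j\ne i}f(x+(j-i)y)\,,
\]
and we apply Theorem~\ref{thm:main} to each $i$, with $q=k-1$. For $\Z_N$ we take $M=N$ and $W\equiv M^{-1/2}$. For $[N]$ we extend $f$ by zero, shift $y$ by $N$, and take $M=2N$ and $W(x,y)=M^{-1/2}1_{x\le N}$.

\begin{remark}
Taking $(a_j,b_j)=(j,1)$ shows that random signs $\eps_d$ give square-root cancellation in the averages $N^{-2}\sum_{x,d\in[N]}\eps_d\,f_1(x+d)\cdots f_q(x+qd)$, up to logarithmic factors, for all bounded $f_1,\dots,f_q$ simultaneously.
\end{remark}

\begin{remark}
The factor $M$ cannot be improved, as one sees by taking $W$ and the $f_j$ constant. The theorem also holds in $\F_\ell^n$ for a fixed prime $\ell$ (Proposition~\ref{prop:vector}). There, if $\ell>2q$, the exponent $5(q-1)/2$ cannot be reduced below $(q-1)/2$ (Proposition~\ref{prop:LB}).
\end{remark}

We now turn to deviation probabilities. The upper tail in a sparse binomial random set is well understood, by the work of Warnke~\cite{War} and of Harel, Mousset and Samotij~\cite{HMS1,HMS2}, whose methods do not bound the Gaussian width. Less is known for $B_m$, a uniformly random $m$ element subset of $\Z_N$ with $N$ prime. Of the $\binom N2$ nontrivial $k$-term progressions, the expected number in $B_m$ is $L^k(m):=\binom N2(m)_k/(N)_k$. We write $D^k(B_m)$ for the deviation of the count from this mean.

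Fiz Pontiveros, Griffiths, Secco and Serra~\cite{FGSS} proved that $\PP(|D^k(B_m)|>a)\le N^{O(1)}e^{-\Omega(a/m)}$, and gave the lower bound $\exp(-O(a^{2/3}N^{2/3}/m))$ for $k=3$. They asked for the order of the log probability, which was unknown even for $m=\Theta(N)$ and $N\ll a\ll N^2$. Theorem~\ref{thm:main} shows that in the dense case the mean-field approximation holds for all $a$ above $N^{3/2}(\log N)^{O(k)}$. In this range we can therefore answer their question with the sharp constant, for every $k$ and both tails.

For a real function $h$ on $\R/\Z$ or on $\Z_N$, let
\[
C_k(h)\,:=\sum_{0\le i<j<l<k}\E_{x,y}\,h(x+iy)\,h(x+jy)\,h(x+ly)\,,
\]
where $x$ and $y$ are independent and uniform. Let $\kappa_k$ be the supremum of $C_k(h)$ over real trigonometric polynomials $h$ on $\R/\Z$ with $\int h=0$ and $\int h^2=1$. We have $\kappa_k\le\binom k3$ by Cauchy--Schwarz, and the example $\cos 2\pi x+\cos4\pi x$ shows that $\kappa_k>0$.

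\begin{theorem}\label{thm:dev}
Let $k\ge3$ and $0<\tau<1/2$. Let $N\to\infty$ through the primes, suppose that $p:=m/N\in[\tau,1-\tau]$, and suppose that
\[
\frac{(\log N)^{5(k-2)/2}}{\sqrt N}\,\ll\,\delta_N\,\ll\,1\,.
\]
Then, for either choice of sign,
\[
\PP\big(\pm D^k(B_m)\ge\delta_NL^k(m)\big)\,=\,\exp\left(-(1+o(1))\,\frac{m}{2(1-p)}\Big(\frac{\delta_N}{\kappa_k}\Big)^{2/3}\right).
\]
\end{theorem}

The method also applies to a random set with an arbitrary distribution, such as $B_m$ conditioned on a deviation. The pinning lemma~\cite{Mon,RT} states that, after conditioning on a few coordinates of a random vector, $k$ independently chosen coordinates are nearly independent. The same is true of the $k$ terms of a random progression, although these have only two degrees of freedom. We write $\HH$ for Shannon entropy.

\begin{theorem}\label{thm:pin}
Let $k\ge3$, $N\ge2$ and $\eps>0$, and let $B$ be any random subset of $\Z_N$. There is a function $Y$ of $B$, with
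\[
\HH(Y)\,=\,O_k\big(\eps^{-2}(\log N)^{5(k-2)}\big)\,,
\]
for which the following holds. On average over $Y$ and over $x,y\in\Z_N$, the conditional law of $(1_B(x+iy))_{0\le i<k}$ given $Y$ is within total variation distance $\eps$ of the product of its marginals.
\end{theorem}

\subsection{Layout of the article}

Section~\ref{sec:overview} outlines the argument and collects the tools we need. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. In Section~\ref{sec:mf} we deduce the mean-field approximation in $B_m$ for general systems of linear forms. Section~\ref{sec:app} contains the proofs of Theorems~\ref{thm:dev} and~\ref{thm:pin} and an application to the Gowers norms. The lower bound in vector spaces is given in Section~\ref{sec:LB}, and Section~\ref{sec:final} lists some open questions.

\section{Overview and auxiliary results}\label{sec:overview}

The proof of Theorem~\ref{thm:main} is elementary and uses no Fourier analysis. We regard the maximising functions $f_j$ as random variables. After a change of variables the sum takes the form $\langle v,Gu\rangle$, where $v=g$, the vector $u$ is one of the $f_j$, and the matrix $G$ contains the others. Our aim is to reveal a small amount of information, after which the unknown part of $v$ has little correlation with $Gu$.

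Write $\bar v$ and $\bar u$ for the conditional means. The expressions $\langle v-\bar v,Gu\rangle$ and $\langle v,G(u-\bar u)\rangle$ differ by two terms in which one of the vectors is known. A known vector may be absorbed into $W$, so these terms are covered by the induction hypothesis. We can thus move the centring between $v$ and $u$ at little cost. Moreover, the vector which is not centred may be restricted to a random progression, by a second moment estimate.

Alternating these two moves, we halve the ranges of $u$ and $v$ in turn, until the range of $u$ is so short that we can afford to reveal $u$ on it. The errors at the $O(\log N)$ steps add up rather than multiply, which is why only logarithmic factors are lost.

Several ingredients have precedents. Conditioning until little more can be learned is the idea behind the pinning lemma~\cite{Mon,RT} and the decompositions of Eldan~\cite{E20}. Passing the randomness from one index of a tensor to another is reminiscent of Lata\l a's work on Gaussian chaos~\cite{Lat}. Telescoping over scales in two variables was used by Kova\v c~\cite{Kov} for the twisted paraproduct.

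\subsection{Notation}

Logarithms are natural. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean norm and inner product, with no normalisation. A random vector $\xi$ on a finite probability space is \emph{incompressible} if
\[
\E\big\|\E[\xi\,|\,Z]\big\|^2\,\le\,\HH(Z)
\]
for every random variable $Z$ on that space. An \emph{atom} of a random variable is one of its level sets of positive probability.

\subsection{Auxiliary results}

Incompressible vectors will take the place of Gaussian vectors in the induction.

\begin{lemma}\label{lem:inc}
Let $\xi$ be incompressible.
\begin{enumerate}
\item[(i)] For every fixed vector $c$ we have $\E\langle\xi,c\rangle^2\le6\|c\|^2$.
\item[(ii)] For every random variable $Y$, the vector $\E[\xi\,|\,Y]$ is incompressible.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:gauss}
Let $g$ be a vector of independent standard Gaussians or uniform signs, and let $Y$ be a function of $g$ taking finitely many values. Then $\E[g\,|\,Y]/\sqrt2$ is incompressible on the space of values of $Y$.
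\end{lemma}

The information that we reveal will be chosen using the function
\[
\Phi(v,u)\,:=\,v^2(9+u^2)\,.
\]
The next lemma is a convexity property of $\Phi$. The factor $\bar v^2$ in it is what allows us to treat vectors $v$ which are bounded only in Euclidean norm.

\begin{lemma}\label{lem:convex}
Let $v$ and $u$ be real random variables on a finite probability space, with means $\bar v$ and $\bar u$, and suppose that $|u|\le1$. Then
\[
\E\,\Phi(v,u)-\Phi(\bar v,\bar u)\,\ge\,\Var(v)+\tfrac12\bar v^2\Var(u)\,.
\]
\end{lemma}

Our last lemma says that a random affine copy of a set is a good sample.

\begin{lemma}\label{lem:sample}
Let $\F$ be a field with $N$ elements and let $I\subseteq\F$ have $n\ge1$ elements. Let $x_0\in\F$ and $r\in\F\setminus\{0\}$ be independent and uniform, and set $\phi:=(N/n)1_{x_0+rI}$. Then $\E[\phi(x)\,|\,r]=1$ for every $x$, and for every $c\in\R^{\F}$,
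\[
\E\Big(\sum_x(\phi(x)-1)c(x)\Big)^2\,\le\,\frac Nn\|c\|^2\,.
\]
\end{lemma}

\subsection{Inequalities from probability theory}\label{sec:prob}

These results are used only from Section~\ref{sec:mf} onwards. The first consists of Sudakov's inequality and its dual form, see~\cite[Section 3.3]{LT}.

\begin{lemma}\label{lem:sud}
Let $g$ be a standard Gaussian vector in $\R^N$, and let $\eta,R>0$.
\begin{enumerate}
\item[(i)] If the points of a finite set $T\subseteq\R^N$ are at pairwise distance at least $\eta$, then $\E\max_{t\in T}\langle g,t\rangle=\Omega(\eta\sqrt{\log|T|})$.
\item[(ii)] If $\|\cdot\|_*$ is a seminorm with $\E\|g\|_*\le\gamma$, then a Euclidean ball of radius $R$ can be covered by $\exp(O(R^2\gamma^2/\eta^2))$ balls of radius $\eta$ in $\|\cdot\|_*$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:ber}
Let $X\in\{0,1\}^N$ have independent coordinates.
\begin{enumerate}
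\item[(i)] For every seminorm, $\E\|X-\E X\|_*\le2\,\E\|g\|_*$.
\item[(ii)] For every convex $\mathcal K\subseteq\R^N$ and $t>0$, we have $\PP(X\in\mathcal K)\,\PP(\dist(X,\mathcal K)\ge t)\le e^{-t^2/4}$, where $\dist$ is Euclidean distance.
\item[(iii)] If the mean of $\sum_xX(x)$ is an integer $m$, then $\PP(\sum_xX(x)=m)\ge1/(N+1)$.
\end{enumerate}
\end{lemma}

Part (i) follows from symmetrisation and the contraction principle~\cite[Section 4.2]{LT}. Part (ii) is Talagrand's inequality~\cite{Tal}. Part (iii) holds because an integer mean is also a mode, by a theorem of Darroch~\cite{Dar}.

We also use the bounded differences inequality and the following form of Bernstein's inequality, for which see~\cite{BLM}. If $Z_1,\dots,Z_N$ are independent and each $Z_i\le b$, where $b>0$, then for $t>0$,
\begin{equation}\label{eq:bern}
\PP\Big(\sum_i(Z_i-\E Z_i)\ge t\Big)\,\le\,\exp\left(\frac{-t^2}{2\sum_i\E Z_i^2+2bt/3}\right).
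\end{equation}

\subsection{Proofs of auxiliary results}

\begin{proof}[Proof of Lemma~\ref{lem:inc}]
For (i), assume that $\|c\|=1$. Let $t>0$, and let $\pi$ be the probability of the event $\langle\xi,c\rangle>t$. Taking $Z$ to be the indicator of this event gives $\pi t^2\le\HH(Z)\le\pi\log(e/\pi)$, and so $\pi\le e^{1-t^2}$. The same holds for $-c$. Integrating, we get $\E\langle\xi,c\rangle^2\le2e<6$.

For (ii), let $v:=\E[\xi\,|\,Y]$, let $Z$ be any random variable, and write $\E[v\,|\,Z]=\psi(Z)$. Independently of everything else, choose a random map $\zeta$ from the values of $Y$ to the values of $Z$, so that each $\zeta(y)$ has the law of $Z$ given $Y=y$. Then $(Y,\zeta(Y))$ has the same law as $(Y,Z)$. Since $v$ is a function of $Y$,
\[
\E\|\psi(Z)\|^2\,=\,\E\langle v,\psi(Z)\rangle\,=\,\E_\zeta\E\langle v,\psi(\zeta(Y))\rangle\,=\,\E_\zeta\E\langle\xi,\psi(\zeta(Y))\rangle\,.
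\]
For each fixed $\zeta$ we may replace $\xi$ by $\E[\xi\,|\,\zeta(Y)]$ on the right. By Cauchy--Schwarz and the incompressibility of $\xi$, the right-hand side is at most $\HH(\zeta(Y)\,|\,\zeta)^{1/2}(\E\|\psi(Z)\|^2)^{1/2}$. As $\HH(\zeta(Y)\,|\,\zeta)\le\HH(Z)$, the result follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
Let $E$ be an event of positive probability and let $c:=\E[g\,|\,E]$. By Jensen's inequality,
\[
e^{\|c\|^2}\,\le\,\E[e^{\langle g,c\rangle}\,|\,E]\,\le\,e^{\|c\|^2/2}/\PP(E)\,,
\]
so $\|c\|^2\le2\log(1/\PP(E))$. Given a function $Z$ of $Y$, average this bound over the atoms of $Z$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:convex}]
Let $\alpha:=v-\bar v$ and $\beta:=u-\bar u$. Then $vu=\bar v\bar u+(u\alpha+\bar v\beta)$, and the term in brackets has mean $\E[\alpha\beta]$. Therefore
\begin{align*}
\E(vu)^2-(\bar v\bar u)^2\,&=\,\E(u\alpha+\bar v\beta)^2+2\bar v\bar u\,\E[\alpha\beta]\\
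&\ge\,\E\big[\bar v^2\beta^2-4|\alpha\bar v\beta|\big]\,\ge\,\E\big[\tfrac12\bar v^2\beta^2-8\alpha^2\big]\,.
\end{align*}
Adding $9(\E v^2-\bar v^2)=9\,\E\alpha^2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
The first claim is clear. The affine maps of $\F$ act transitively on ordered pairs of distinct points. So for $x\ne x'$ we have $\E[\phi(x)\phi(x')]=\theta$, where $\theta:=\frac{N(n-1)}{n(N-1)}\in[0,1]$. Since $\E\phi(x)^2=N/n$, the expectation in the lemma equals $(N/n-\theta)\|c\|^2-(1-\theta)(\sum_xc(x))^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We prove two sequences of statements, $P_q$ and $Q_q$, by a single induction on $q\ge 1$. Set $e_q:=5(q-1)/2$. Given integer pairs $(a_1,b_1),\dots,(a_q,b_q)$, a \emph{product} on $\Z^2$ or $\Z_N^2$ is a function
\[
F(x,y)\,=\,\prod_{j=1}^qf_j(a_jx+b_jy)\,,
\]
where the $f_j$ are functions from $\Z$, or respectively $\Z_N$, to $\{-1,1\}$. In this section all constants may depend on the pairs $(a_j,b_j)$, and on nothing else. The random objects in each statement are defined on a common finite probability space and may depend on one another in any way. The matrix $W$ is not random.

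\medskip
$\mathbf{P_q}$: \textit{Suppose that every $b_j\ne0$. Let $M\ge1$, let $W$ be a normalised $M\times M$ matrix, let $\xi\in\R^M$ be incompressible and let $F$ be a random product on $\Z^2$. Then}
\[
\Big|\,\E\sum_{x,y\in[M]}\xi(x)W(x,y)F(x,y)\Big|\,=\,O\big(M(\log2M)^{e_q}\big)\,.
\]

$\mathbf{Q_q}$: \textit{Suppose that every $a_j\ne0$ and every $b_j\ne0$. Let $N$ be prime and let $W$ be a normalised matrix indexed by $\Z_N^2$. Let $F$ be a random product on $\Z_N^2$, and set $G(x,y):=W(x,y)F(x,y)$. Let $v\in\R^{\Z_N}$ and $u\in\{-1,1\}^{\Z_N}$ be random vectors. Then for every $K\ge1$ there is a random variable $Y$ with $\HH(Y)=O(K\log N)$ and}
\[
\big|\E\big\langle v-\E[v\,|\,Y],\,Gu\big\rangle\big|\,=\,O\left(N(\log N)^{e_q+1}\Big(\frac{\E\|v\|^2}{K}\Big)^{1/2}\right).
\]

The sum in $P_q$ is linear in each $f_j$, so its largest absolute value over $[-1,1]$-valued functions is attained by $\{-1,1\}$-valued ones. Hence $P_q$ implies the same bound for random $[-1,1]$-valued $f_j$.

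It also implies Theorem~\ref{thm:main}. Let $F$ be a product, restricted to $[M]^2$, which attains the maximum for the given $g$. There are finitely many possibilities for $F$, and the expectation in the theorem is unchanged if we replace $g$ by $\E[g\,|\,F]$ while keeping $F$. We then apply Lemma~\ref{lem:gauss} and $P_q$.

It remains to prove $P_1$ and the implications $P_q\Rightarrow Q_q\Rightarrow P_{q+1}$.

\subsection{The base case -- $P_1$}

For each integer $z$ define $c_z\in\R^M$ as follows. Set $c_z(x):=W(x,y)$ if there is $y\in[M]$ with $a_1x+b_1y=z$, and $c_z(x):=0$ otherwise. Such a $y$ is unique because $b_1\ne0$. Only $O(M)$ of the vectors $c_z$ are nonzero, and $\sum_z\|c_z\|^2\le M$. The sum in $P_1$ equals $\sum_zf_1(z)\langle\xi,c_z\rangle$. By Lemma~\ref{lem:inc}(i) and Cauchy--Schwarz, its expected absolute value is at most $\sqrt6\sum_z\|c_z\|=O(M)$.

\subsection{P implies Q}

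Assume $P_q$, and let $N,W,F,v,u,K$ be as in $Q_q$. By scaling we may assume that $\E\|v\|^2=1$.

We begin by choosing the progressions to which $v$ and $u$ will be restricted. Let $n_s:=\lceil N/2^s\rceil$, and let $S$ be the least $s\ge0$ with $n_s\le2K$. Then $n_s\ge n_{s-1}/2>K$ for $1\le s\le S$. Given $x_0,y_0\in\Z_N$ and $r\in\Z_N\setminus\{0\}$, set
\[
A_s:=x_0+r[n_s]\,,\qquad A'_t:=y_0+r[n_t]\,,\qquad\phi_s:=\frac N{n_s}1_{A_s}\,,\qquad\chi_t:=\frac N{n_t}1_{A'_t}\,.
\]
Note that $\phi_0\equiv\chi_0\equiv1$. We use the boxes $A_s\times A'_t$ with $(s,t)$ in
\[
\cB\,:=\,\{(0,0),(1,0),(1,1),(2,1),\dots,(S,S-1),(S,S)\}\,,
\]
and we have $|\cB|=2S+1=O(\log N)$. For $(s,t)\in\cB$ define
\[
W_{st}(x,y):=\sqrt{\phi_s(x)\chi_t(y)}\,W(x,y)\,,\qquad
\Gamma_{st}(v',u'):=\sum_{x,y}\phi_s(x)\chi_t(y)\,v'(x)G(x,y)u'(y)\,.
\]
We need to control the following four quantities:
\begin{align*}
R_s&:=\E\sum_x\phi_s(x)v(x)^2\,,
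&U_{st}&:=\E\sum_x\phi_s(x)\Big(\sum_y(\chi_t(y)-1)G(x,y)u(y)\Big)^2,\\
R'_{st}&:=\E\sum_{x,y}W_{st}(x,y)^2v(x)^2\,,
&V_{st}&:=\E\sum_y\chi_t(y)\Big|\sum_x(\phi_s(x)-1)v(x)G(x,y)\Big|\,.
\end{align*}

\begin{lemma}\label{lem:boxes}
There is a choice of $x_0,y_0,r$ for which
\[
\sum_{(s,t)\in\cB}\Big(R_s+R'_{st}+\frac K{N^2}U_{st}+\frac{\sqrt K}NV_{st}\Big)\,\le\,4|\cB|\,.
\]
\end{lemma}

\begin{proof}
Choose $x_0,y_0,r$ uniformly, independently of each other and of $(v,u,F)$. Given $(y_0,r)$ each $\phi_s(x)$ has mean $1$, and given $(x_0,r)$ each $\chi_t(y)$ has mean $1$. Since $W$ is normalised, it follows that $R_s$ and $R'_{st}$ have mean at most $1$.

We have $U_{st}=0$ if $t=0$. If $t\ge1$ then $n_t>K$. Averaging first over $x_0$ and then applying Lemma~\ref{lem:sample}, we find that $U_{st}$ has mean at most
\[
\frac NK\sum_{x,y}W(x,y)^2\,\le\,\frac{N^2}K\,.
\]
Similarly $V_{st}=0$ if $s=0$. If $s\ge1$, we average first over $y_0$, and find that $V_{st}$ has mean at most
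\[
\sum_y\Big(\frac NK\,\E\sum_xv(x)^2W(x,y)^2\Big)^{1/2}\,\le\,\sqrt N\,\Big(\frac NK\,\E\sum_{x,y}v(x)^2W(x,y)^2\Big)^{1/2}\,\le\,\frac N{\sqrt K}\,.
\]
So the sum in the lemma has mean at most $4|\cB|$.
\end{proof}

Fix such a choice of $x_0,y_0,r$. We next choose $Y$. We write $\bar v:=\E[v\,|\,Y]$ and $\bar u:=\E[u\,|\,Y]$.

\begin{lemma}\label{lem:Y}
There is a random variable $Y$, with $\HH(Y)=O(K\log N)$, which determines the restriction of $u$ to $A'_S$ and satisfies
\[
\big|\E\,\Gamma_{st}(v-\bar v,\bar u)\big|+\big|\E\,\Gamma_{st}(\bar v,u-\bar u)\big|\,=\,O\big(N(\log N)^{e_q}/\sqrt K\big)
\]
for every $(s,t)\in\cB$.
\end{lemma}

\begin{proof}
Define the energy of a random variable $Y$ to be
\[
\cE(Y)\,:=\,\E\sum_{(s,t)\in\cB}\ \sum_{x,y}W_{st}(x,y)^2\,\Phi\big(\bar v(x),\bar u(y)\big)\,.
\]
Since $|\bar u(y)|\le1$ and $\E\bar v(x)^2\le\E v(x)^2$, Lemma~\ref{lem:boxes} gives $0\le\cE(Y)\le40|\cB|$. Among the random variables which determine $u|_{A'_S}$, let $Y$ maximise
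\[
\cE(Y)-\HH(Y)/K\,.
\]
A maximiser exists because the probability space has finitely many partitions. Comparing $Y$ with $u|_{A'_S}$ itself, whose entropy is at most $n_S\log2\le2K$, we obtain
\[
\HH(Y)\,\le\,2K+40K|\cB|\,=\,O(K\log N)\,.
\]

Fix an atom of $Y$, and write $\E'$, $\Var'$ and $\HH'$ for expectation, variance and entropy conditional on it. On this atom $\bar v$ and $\bar u$ are fixed vectors. Let $Z$ be any random variable on the atom. Splitting the atom according to $Z$ cannot increase $\cE-\HH/K$. We apply Lemma~\ref{lem:convex} to the pairs $\big(\E'[v(x)\,|\,Z],\,\E'[u(y)\,|\,Z]\big)$. It shows that every box makes a nonnegative contribution to the change in energy, and hence that, for each $(s,t)\in\cB$,
\begin{equation}\label{eq:stable}
\sum_{x,y}W_{st}(x,y)^2\Big(\Var'\big(\E'[v(x)\,|\,Z]\big)+\tfrac12\bar v(x)^2\Var'\big(\E'[u(y)\,|\,Z]\big)\Big)\,\le\,\frac{\HH'(Z)}K\,.
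\end{equation}

Now fix $(s,t)$, and let
\[
\rho(x):=\Big(\sum_yW_{st}(x,y)^2\Big)^{1/2},\qquad\rho'(y):=\Big(\sum_x\bar v(x)^2W_{st}(x,y)^2\Big)^{1/2}.
\]
By~\eqref{eq:stable}, the two vectors
\[
\xi(x):=\sqrt K\,\rho(x)\big(v(x)-\bar v(x)\big)\,,\qquad\xi'(y):=\sqrt{K/2}\;\rho'(y)\big(u(y)-\bar u(y)\big)
\]
are incompressible on the atom. With the convention $0/0=0$, we have
\begin{align}
\Gamma_{st}(v-\bar v,\bar u)\,&=\,\frac{N}{\sqrt{Kn_sn_t}}\sum_{x,y}\xi(x)\cdot\frac{W_{st}(x,y)\bar u(y)}{\rho(x)}\cdot F(x,y)\,,\label{eq:first}\\
\Gamma_{st}(\bar v,u-\bar u)\,&=\,\frac{\sqrt2\,N}{\sqrt{Kn_sn_t}}\sum_{x,y}\xi'(y)\cdot\frac{\bar v(x)W_{st}(x,y)}{\rho'(y)}\cdot F(x,y)\,.\label{eq:second}
\end{align}
The middle factor in~\eqref{eq:first} is a normalised matrix, and the one in~\eqref{eq:second} is the transpose of a normalised matrix. Both are fixed on the atom and vanish outside $A_t\times A'_t$.

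Identify $A_t\times A'_t$ with $[n_t]^2$ by writing $(x,y)=(x_0+ri,\,y_0+ri')$. Because the two progressions have the same common difference, $f_j(a_jx+b_jy)$ is a function of the integer $a_ji+b_ji'$. So $F$ becomes a product on $\Z^2$ with the same pairs $(a_j,b_j)$. We may therefore apply $P_q$ on the atom, with $M=n_t$, to the sum in~\eqref{eq:first}. Since every $a_j\ne0$, we may also apply it to the sum in~\eqref{eq:second}, with the two variables interchanged.

As $n_t\le2n_s$, both conditional expectations are $O(N(\log N)^{e_q}/\sqrt K)$ in absolute value. Averaging over the atoms completes the proof.
\end{proof}

We can now prove $Q_q$, with $Y$ as in Lemma~\ref{lem:Y}. For $0\le s,t\le S$ let
\[
\lambda_s:=\E\sum_x\phi_s(x)\,(v-\bar v)(x)\,(Gu)(x)\,,\qquad
\mu_t:=\E\sum_y\chi_t(y)\,(u-\bar u)(y)\,(G^{\mathsf T}v)(y)\,.
\]
Our goal is to bound $|\lambda_0|$. We know that $\mu_S=0$, since $Y$ determines $u$ on $A'_S$.

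Let $(s,t)\in\cB$. By Cauchy--Schwarz and the bound $\E(v(x)-\bar v(x))^2\le\E v(x)^2$,
\[
\big|\lambda_s-\E\,\Gamma_{st}(v-\bar v,u)\big|\,\le\,\sqrt{R_sU_{st}}\,\le\,\frac N{\sqrt K}\Big(R_s+\frac K{N^2}U_{st}\Big)\,.
\]
Since $|u(y)-\bar u(y)|\le2$, we also have
\[
\big|\mu_t-\E\,\Gamma_{st}(v,u-\bar u)\big|\,\le\,2V_{st}\,.
\]
By bilinearity,
\[
\Gamma_{st}(v-\bar v,u)-\Gamma_{st}(v,u-\bar u)\,=\,\Gamma_{st}(v-\bar v,\bar u)-\Gamma_{st}(\bar v,u-\bar u)\,,
\]
and Lemma~\ref{lem:Y} bounds the expectation of the right-hand side. The consecutive terms of the sequence $\lambda_0,\mu_0,\lambda_1,\mu_1,\dots,\lambda_S,\mu_S$ are indexed by exactly the pairs in $\cB$. So, by Lemma~\ref{lem:boxes},
\[
|\lambda_0|\,\le\sum_{(s,t)\in\cB}|\lambda_s-\mu_t|\,\le\,\frac{8N|\cB|}{\sqrt K}+O\left(\frac{N|\cB|(\log N)^{e_q}}{\sqrt K}\right)\,=\,O\left(\frac{N(\log N)^{e_q+1}}{\sqrt K}\right).
\]
This proves $Q_q$.

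\subsection{Q implies P}

Assume $Q_q$, and let $M,W,\xi,F$ be as in $P_{q+1}$. We first bring the sum into the form $\langle\xi,Gu\rangle$.

Let $c:=\max_j(|a_j|+|b_j|)$, and choose a prime $N$ with $2cM<N\le4cM$. Regard $[M]$ as a subset of $\Z_N$, and extend $W$ and $\xi$ by zero. The integers in $[-cM,cM]$ are distinct modulo $N$, so we may regard $F$ as a product on $\Z_N^2$.

Write $(a,b):=(a_{q+1},b_{q+1})$ and substitute $y':=ax+by$. This permutes the entries within each row of $W$, so $W$ remains normalised. We have
\[
a_jx+b_jy\,=\,b^{-1}\big((a_jb-ab_j)x+b_jy'\big)\qquad\text{in }\Z_N\,.
\]
The factors of $F$ with $a_jb=ab_j$, which include the last one, are functions of $y'$ alone. Call their product $u(y')$. There are at most $q$ other factors, and their pairs $(a_jb-ab_j,\,b_j)$ have both entries nonzero. If there are fewer than $q$, we add constant factors with the pair $(1,1)$. The sum in $P_{q+1}$ now equals $\langle\xi,Gu\rangle$, with $G$ and $u$ as in $Q_q$. Each entry of $Gu$ is at most $\sqrt N$ in absolute value, so $\|Gu\|\le N$.

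Let $C_0\ge1$ be a constant such that $\HH(Y)\le C_0K\log N$ in $Q_q$. We define incompressible vectors $v_0,v_1,\dots$, starting from $v_0:=\xi$, and write $\sigma_i^2:=\E\|v_i\|^2$. If $\sigma_i^2<4C_0\log N$ we stop. Otherwise we apply $Q_q$ to $v_i$, with the same $G$ and $u$, and with
\[
K\,:=\,\frac{\sigma_i^2}{4C_0\log N}\,\ge\,1\,.
\]
This gives a random variable $Y_i$ with $\HH(Y_i)\le\sigma_i^2/4$. We set $v_{i+1}:=\E[v_i\,|\,Y_i]$, so that
\[
\big|\E\langle v_i-v_{i+1},Gu\rangle\big|\,=\,O\big(N(\log N)^{e_q+3/2}\big)\,.
\]
The vector $v_{i+1}$ is incompressible by Lemma~\ref{lem:inc}(ii). Since $v_i$ is incompressible, we have $\sigma_{i+1}^2\le\HH(Y_i)\le\sigma_i^2/4$.

By Lemma~\ref{lem:inc}(i) we have $\sigma_0^2\le6N$, so the process stops at some $i_0=O(\log N)$. At that point $|\E\langle v_{i_0},Gu\rangle|\le\sigma_{i_0}N=O(N\sqrt{\log N})$. Summing over the steps gives
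\[
|\E\langle\xi,Gu\rangle|\,=\,O\big(N(\log N)^{e_q+5/2}\big)\,=\,O\big(M(\log2M)^{e_{q+1}}\big)\,.
\]
This proves $P_{q+1}$, and completes the proof of Theorems~\ref{thm:main} and~\ref{thm:gw}.\qed

\subsection{Vector spaces}

The same argument gives the following result.

\begin{prop}\label{prop:vector}
Let $\ell$ be prime, let $n\ge1$ and $N:=\ell^n$, and let $a_j,b_j\in\F_\ell$ for $j\in[q]$, with every $b_j\ne0$. Let $W$ be a normalised matrix indexed by $\F_\ell^n\times\F_\ell^n$, and let $g$ be a standard Gaussian vector. Then
\[
\E\max_{f_1,\dots,f_q\colon\F_\ell^n\to[-1,1]}\ \sum_{x,y}g(x)W(x,y)\prod_{j=1}^qf_j(a_jx+b_jy)\,=\,O_{\ell,q}\big(N(\log N)^{5(q-1)/2}\big)\,.
\]
\end{prop}

\begin{proof}
State both $P_q$ and $Q_q$ for finite vector spaces over $\F_\ell$, with coefficients in $\F_\ell$. The base case is unchanged, and in the proof that $Q_q\Rightarrow P_{q+1}$ no embedding is needed.

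In the proof that $P_q\Rightarrow Q_q$, identify $\F_\ell^n$ with the field of order $N$, so that Lemma~\ref{lem:sample} applies. Replace the intervals $[n_s]$ by nested subspaces $I_s$ of size $n_s:=N/\ell^s$, and let $S$ be the least $s\ge 0$ with $n_s\le\ell K$. Multiplication by $r$ is $\F_\ell$-linear, so $F$ again becomes a product on $I_t\times I_t$. The bounds $n_S\le\ell K$ and $n_t\le\ell n_s$ affect only the constants.
\end{proof}

\section{Deviations in $B_m$ -- the mean-field approximation}\label{sec:mf}

Fix a system $\Psi=(\psi_1,\dots,\psi_k)$ of $k\ge3$ integer linear forms in $d$ variables, any two of which are linearly independent. Let $N$ be a large prime. For functions on $\Z_N$ set
\[
\Lambda(f_1,\dots,f_k)\,:=\,\E_{z\in\Z_N^d}\prod_{i=1}^kf_i(\psi_i(z))\,,\qquad\Lambda(f):=\Lambda(f,\dots,f)\,.
\]
Let $\|h\|_\Psi$ be the maximum of $|\Lambda(f_1,\dots,f_k)|$ over all choices in which one of the $f_i$ is $h$ and the others take values in $[-1,1]$. This is a seminorm, and $\|h\|_\Psi\le N^{-1}\sum_x|h(x)|$. Changing one function at a time gives
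\begin{equation}\label{eq:count}
|\Lambda(f)-\Lambda(f')|\,\le\,k\|f-f'\|_\Psi\qquad\text{for all }f,f'\colon\Z_N\to[0,1]\,.
\end{equation}

\begin{lemma}\label{lem:width}
There is a constant $C_\Psi\ge1$ such that $\E\|g\|_\Psi\le\gamma$, where
\[
\gamma\,:=\,C_\Psi N^{-1/2}(\log N)^{5(k-2)/2}\,.
\]
\end{lemma}

\begin{proof}
It suffices to treat each position $i$ of $g$ separately. No other form vanishes identically on the kernel of $\psi_i$. So there is $\mathbf b\in\Z^d$ with $\psi_i(\mathbf b)=0$ and $\psi_j(\mathbf b)\ne0$ for all $j\ne i$. Choose also $\mathbf a\in\Z^d$ with $\psi_i(\mathbf a)\ne0$.

In the definition of $\Lambda$, replace $z$ by $z+x\mathbf a+y\mathbf b$ and average over $x,y\in[N]$. For each fixed $z$ the Gaussians $g(\psi_i(z)+x\psi_i(\mathbf a))$, for $x\in[N]$, are independent. We move the maximum inside the average over $z$ and apply Theorem~\ref{thm:main}, with $W\equiv N^{-1/2}$ and the pairs $(\psi_j(\mathbf a),\psi_j(\mathbf b))$ for $j\ne i$.
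\end{proof}

Fix $\tau>0$ and suppose that $p=m/N\in[\tau,1-\tau]$. Let
\[
I_p(t):=t\log\frac tp+(1-t)\log\frac{1-t}{1-p}\,,\qquad I(f):=\sum_xI_p(f(x))\,,
\]
and recall that $I_p(t)\ge2(t-p)^2$. For a closed set $J\subseteq\R$, let $J^\eps$ be the set of points within distance $\eps$ of $J$, and let
\[
\cI(J)\,:=\,\min\Big\{I(f)\,:\,f\colon\Z_N\to[0,1],\ \sum_xf(x)=m,\ \Lambda(f)\in J\Big\}\,,
\]
with $\min\emptyset=\infty$. The passage from a bound on the width to a statement of the following kind is by now standard~\cite{E18,Aug}. We give a short proof for the model $B_m$, using a cover by convex sets as in Cook and Dembo~\cite{CoD}.

\begin{prop}\label{prop:mf}
Suppose that $\eps=\eps_N\gg\gamma$. Then, uniformly over closed sets $J$,
\begin{enumerate}
\item[(i)] $\PP\big(\Lambda(1_{B_m})\in J\big)\,\le\,N^{O(1)}\exp\big(-(1-o(1))\,\cI(J^\eps)\big)$,
\item[(ii)] $\PP\big(\Lambda(1_{B_m})\in J^\eps\big)\,\ge\,N^{-O(1)}\exp\big(-\cI(J)-O(\sqrt{\cI(J)\log N})\big)$.
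\end{enumerate}
\end{prop}

\begin{proof}
Write $\PP_f$ for the law of a vector $X\in\{0,1\}^{\Z_N}$ with independent coordinates and mean $f$. Then $1_{B_m}$ has law $\PP_p$ conditioned on $\sum_xX(x)=m$.

For (i), let $\cA$ be the set of $X$ with $\sum_xX(x)=m$ and $\Lambda(X)\in J$. We may assume that $\cA$ is nonempty. Write $\PP_p(\cA)=e^{-R}$, and note that $R\ge1$ for large $N$. By Lemma~\ref{lem:ber}(iii), the probability in (i) is at most $(N+1)e^{-R}$.

The convex set $\mathcal K:=\{f:\|f-p\|_\Psi\le4\gamma\}$ has probability at least $1/2$, by Lemma~\ref{lem:ber}(i) and Markov's inequality. So by Lemma~\ref{lem:ber}(ii),
\[
\PP_p\big(\dist(X,\mathcal K)\ge4\sqrt R\big)\,\le\,2e^{-4R}\,\le\,e^{-R}/2\,.
\]
Let $\eta:=\eps/(4k)$, which is at least $4\gamma$ for large $N$. By Lemma~\ref{lem:sud}(ii), the points within distance $4\sqrt R$ of $\mathcal K$ can be covered by $\exp(O(R\gamma^2/\eta^2))=e^{o(R)}$ balls of radius $2\eta$ in $\|\cdot\|_\Psi$. Hence there is a set $\cA'\subseteq\cA$, of diameter at most $\eps/k$ in this seminorm, with $\PP_p(\cA')\ge e^{-(1+o(1))R}/2$.

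Let $f$ be the mean of $X$ given $\cA'$. Then $\sum_xf(x)=m$, and $\Lambda(f)\in J^\eps$ by~\eqref{eq:count}. The law of $X$ given $\cA'$ has relative entropy $-\log\PP_p(\cA')$ with respect to $\PP_p$. This is at least the sum of the relative entropies of its marginals, which is $I(f)$. So $\cI(J^\eps)\le(1+o(1))R+\log2$, and (i) follows.

For (ii), we may assume that some $f$ attains $\cI(J)$. Let $X$ have law $\PP_f$. By Lemma~\ref{lem:ber}(i) and the bounded differences inequality,
\[
\|X-f\|_\Psi\,\le\,2\gamma+\sqrt{(\log N)/N}\,\le\,\eps/k
\]
with probability at least $1-N^{-2}$, and in that case $\Lambda(X)\in J^\eps$.

The quantity $\log(\PP_f(X)/\PP_p(X))$ is a sum of independent terms $Z_x\le\log(1/\tau)$, and it has mean $I(f)$. Using $s(\log s)^2\le(s-1)^2$, we get
\[
\E Z_x^2\,\le\,\frac{(f(x)-p)^2}{p(1-p)}\,=\,O\big(I_p(f(x))\big)\,.
\]
So by~\eqref{eq:bern} there is $b=I(f)+O(\sqrt{I(f)\log N}+\log N)$ such that $\sum_xZ_x\le b$ with probability at least $1-N^{-2}$. By Lemma~\ref{lem:ber}(iii), both of these events hold together with $\sum_xX(x)=m$ with probability at least $1/(2N)$. The set of such $X$ therefore has probability at least $e^{-b}/(2N)$ under $\PP_p$. Conditioning on $\sum_xX(x)=m$ can only increase this probability.
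\end{proof}

\section{Arithmetic configurations in random sets}\label{sec:app}

\subsection{$k$-progressions in $B_m$}

Let $\Psi$ be the system $(x+iy)_{0\le i<k}$. To prove Theorem~\ref{thm:dev} we solve the variational problem near its minimum. In this subsection the $L^1$ and $L^2$ norms and the Fourier coefficients are taken with respect to the uniform probability measure. We first compare $\Z_N$ with the circle.

\begin{lemma}\label{lem:circle}
If $h\colon\Z_N\to\R$ has mean zero, then $|C_k(h)|\le(\kappa_k+o(1))\|h\|_{L^2}^3$, uniformly in $h$ as $N\to\infty$ through the primes.
\end{lemma}

\begin{proof}
Assume that $\|h\|_{L^2}=1$. Both on $\Z_N$ and on $\R/\Z$, the term of $C_k(h)$ indexed by $i<j<l$ equals
\[
\sum_r\hat h(c_1r)\,\hat h(c_2r)\,\hat h(c_3r)\,,
\]
where $(c_1,c_2,c_3)$ is $(l-j,\,i-l,\,j-i)$ divided by the greatest common divisor of its entries. In both cases this is the sum over the triples of frequencies $(r_1,r_2,r_3)$ with $c_2r_1=c_1r_2$ and $c_3r_1=c_1r_3$.

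Fix $\eta>0$. By Cauchy--Schwarz and Parseval's identity, deleting the Fourier coefficients of modulus less than $\eta$ changes $C_k(h)$ by $O(\eta)$. The remaining frequencies form a symmetric set $\Sigma\subseteq\Z_N\setminus\{0\}$ of size $n\le\eta^{-2}$.

Join $r,r'\in\Sigma$ if $ar=br'$ for some integers $a,b$ with $1\le|a|,|b|\le k$. In each component of this graph choose a root $r_0$. Every $r$ in the component equals $\lambda r_0$ for some rational $\lambda$ which is a product of at most $n$ such ratios $a/b$. For large $N$, distinct rationals with numerator and denominator at most $k^{n+1}$ in absolute value are distinct modulo $N$. In particular $\lambda$ is unique.

Assign a different prime $\pi>k$ to each component, and set $\iota(r):=\lambda\pi(k!)^n$. Then $\iota\colon\Sigma\to\Z\setminus\{0\}$ has the property that $ar=br'$ if and only if $a\iota(r)=b\iota(r')$, for all $a,b$ as above. In particular $\iota$ is injective and odd. So $\sum_{r\in\Sigma}\hat h(r)e^{2\pi\mathrm i\,\iota(r)x}$ is a real trigonometric polynomial with mean zero and norm at most $1$, and it has the same value of $C_k$ as the truncation of $h$. Since $C_k$ is odd, this gives $|C_k(h)|\le\kappa_k+O(\eta)$, and $\eta$ was arbitrary.
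\end{proof}

\begin{lemma}\label{lem:var}
Let $0<\theta=o(1)$, and let $J$ be $[p^k+\theta,\infty)$ or $(-\infty,p^k-\theta]$. Then
\[
\cI(J)\,=\,(1+o(1))\,\frac N{2p(1-p)}\Big(\frac\theta{\kappa_k\,p^{k-3}}\Big)^{2/3}.
\]
\end{lemma}

\begin{proof}
Write $f=p+h$, where $h$ has mean zero and $|h|\le1$, and expand $\Lambda(f)$. Any two terms of a random progression are independent and uniform. So the terms with one or two factors $h$ vanish, and by Cauchy--Schwarz those with at least four are $O(\|h\|_{L^2}^4)$. Thus
\begin{equation}\label{eq:expand}
\Lambda(p+h)\,=\,p^k+p^{k-3}C_k(h)+O\big(\|h\|_{L^2}^4\big)\,.
\end{equation}
We also have $I_p(p+t)=(1+O(|t|))\,t^2/(2p(1-p))$.

For the upper bound, fix $\eta>0$ and a trigonometric polynomial $h_0$ as in the definition of $\kappa_k$, with $C_k(h_0)>0$. For large $N$, the function $x\mapsto h_0(x/N)$ on $\Z_N$ has the same mean, norm and value of $C_k$ as $h_0$. Take $h(x):=\pm\rho\,h_0(x/N)$, where $\rho^3p^{k-3}C_k(h_0)=(1+\eta)\theta$. For the appropriate sign and large $N$, we have $\Lambda(p+h)\in J$ by~\eqref{eq:expand}. Moreover $I(p+h)=(1+o(1))N\rho^2/(2p(1-p))$. Now let $\eta\to0$ and $C_k(h_0)\to\kappa_k$.

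For the lower bound, let $p+h$ attain $\cI(J)$, and define $\rho>0$ by $\cI(J)=N\rho^2/(2p(1-p))$. Then $\rho=o(1)$ by the upper bound, and $\|h\|_{L^2}=O(\rho)$. Let $h'$ be the function $h1_{|h|\le\sqrt\rho}$ minus its mean. Then
\[
\|h'\|_{L^2}\le(1+o(1))\rho\qquad\text{and}\qquad\|h-h'\|_{L^1}=O(\rho^{3/2})\,.
\]
Each trilinear average in $C_k$ is bounded by the $L^1$ norm of any one of its arguments times the $L^2$ norms of the other two. Hence $C_k(h)=C_k(h')+O(\rho^{7/2})$. By~\eqref{eq:expand} and Lemma~\ref{lem:circle} we get $\theta\le(\kappa_kp^{k-3}+o(1))\rho^3$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dev}]
The number of nontrivial progressions in $B_m$ is $(N^2\Lambda(1_{B_m})-m)/2$, and $L^k(m)=p^kN^2/2+O(N)$. So the event in the theorem has the form $\Lambda(1_{B_m})\in J$, where $J$ is as in Lemma~\ref{lem:var} and $\theta=(1+o(1))\delta_Np^k$.

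By assumption we can choose $\eps$ with $\gamma\ll\eps\ll\theta$. Apply Proposition~\ref{prop:mf}(i) to $J$, and Proposition~\ref{prop:mf}(ii) to the half-line with $\theta+\eps$ in place of $\theta$. By Lemma~\ref{lem:var}, both values of $\cI$ which appear are
\[
(1+o(1))\,\frac N{2p(1-p)}\Big(\frac{\delta_Np^3}{\kappa_k}\Big)^{2/3}\,=\,(1+o(1))\,\frac m{2(1-p)}\Big(\frac{\delta_N}{\kappa_k}\Big)^{2/3}.
\]
This is much larger than $\log N$, so the error terms are negligible.
\end{proof}

\subsection{Arbitrary random sets}

Here we use $P_{k-1}$ directly, with weights that are signs.

\begin{proof}[Proof of Theorem~\ref{thm:pin}]
Let $f:=1_B$ and $K>0$. Choose a function $Y$ of $B$ which maximises $\E\|\bar f\|^2/N-\HH(Y)/K$, where $\bar f:=\E[f\,|\,Y]$. Comparison with a constant $Y$ gives $\HH(Y)\le K$. Fix an atom of $Y$, and write $\E'$ for expectation conditional on it. Splitting the atom cannot increase the quantity we maximised, so $\sqrt{K/N}\,(f-\bar f)$ is incompressible on the atom.

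Write $f^{(1)}:=f$ and $f^{(0)}:=1-f$, and similarly for $\bar f$. For $\sigma\in\{0,1\}^k$ let
\[
\Delta_\sigma(x,y)\,:=\,\E'\prod_{i=0}^{k-1}f^{(\sigma_i)}(x+iy)-\prod_{i=0}^{k-1}\bar f^{(\sigma_i)}(x+iy)\,.
\]
The total variation distance in the theorem is $\frac12\sum_\sigma|\Delta_\sigma(x,y)|$. Changing one factor at a time,
\[
\Delta_\sigma(x,y)\,=\,\sum_{i=0}^{k-1}\pm\,\E'\Big[(f-\bar f)(x+iy)\prod_{j<i}\bar f^{(\sigma_j)}(x+jy)\prod_{j>i}f^{(\sigma_j)}(x+jy)\Big]\,.
\]
Multiply by the sign of $\Delta_\sigma(x,y)$, which is fixed on the atom, and sum over $x$ and $y$. In the $i$th term replace $x$ by $x-iy$. We may then apply $P_{k-1}$ with $M=N$, the pairs $(1,j-i)$ for $j\ne i$, and a matrix $W$ with entries $\pm N^{-1/2}$. This gives
\[
\frac1{N^2}\sum_{x,y}|\Delta_\sigma(x,y)|\,=\,O_k\big((\log N)^{e_{k-1}}/\sqrt K\big)\,.
\]
It remains to take $K$ to be a large constant multiple of $\eps^{-2}(\log N)^{2e_{k-1}}$.
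\end{proof}

\subsection{Linear systems and Gowers norms}

A bound on the width also limits the number of functions that can be told apart by counting linear patterns.

\begin{corollary}\label{cor:cover}
Let $\Psi$ be as in Section~\ref{sec:mf}, let $s\ge2$, let $N$ be a large prime and let $\eps>0$. The functions $\Z_N\to[-1,1]$ can be partitioned into
\begin{enumerate}
\item[(i)] $\exp\big(O_\Psi(\eps^{-2}(\log N)^{5(k-2)})\big)$ classes of diameter at most $\eps$ in $\|\cdot\|_\Psi$, and into
\item[(ii)] $\exp\big(O_s(\eps^{-2^{s+1}}(\log N)^{5(2^s-2)})\big)$ classes of diameter at most $\eps$ in the Gowers norm $U^s$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Lemma~\ref{lem:width} and Lemma~\ref{lem:sud}(ii), with $R=\sqrt N$. For (ii), let $\Psi$ consist of the $2^s$ forms $x+\omega\cdot(y_1,\dots,y_s)$ with $\omega\in\{0,1\}^s$. If $|h|\le2$ then $\|h\|_{U^s}^{2^s}=\Lambda(h)\le2^{2^s}\|h\|_\Psi$. So we may apply (i) with $(\eps/2)^{2^s}$ in place of $\eps$.
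\end{proof}

The logarithm of the number of classes is polynomial in $1/\eps$, so (ii) remains nontrivial when $\eps$ is a small negative power of $N$. By comparison, the bounds in the inverse theorem of Leng, Sah and Sawhney~\cite{LSS} are quasipolynomial in $1/\eps$. Unlike an inverse theorem, the corollary gives no algebraic description of the classes.

\section{Lower bounds}\label{sec:LB}

In vector spaces the exponent of the logarithm must grow linearly with $q$. The examples are polynomial phases, which are also the obstruction in Altman's work on random differences~\cite{Alt}.

\begin{prop}\label{prop:LB}
Let $q\ge2$ and let $\ell>2q$ be prime. Take $(a_j,b_j)=(1,j)$ and $W\equiv N^{-1/2}$. Then the expectation in Proposition~\ref{prop:vector} is $\Omega_{\ell,q}\big(N(\log N)^{(q-1)/2}\big)$.
\end{prop}

\begin{proof}
Let $P$ be a polynomial on $\F_\ell^n$ of degree at most $q-1$. Its $q$th differences vanish, so
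\[
P(x)\,=\,\sum_{j=1}^q(-1)^{j-1}\binom qjP(x+jy)\,.
\]
It follows that $t_P(x):=\cos(2\pi P(x)/\ell)$ is a sum of at most $2^q$ functions of the form $\prod_jf_j(x+jy)$, with each $f_j$ taking values in $[-1,1]$. The expectation is therefore at least $2^{-q}\sqrt N\,\E\max_P\langle g,t_P\rangle$.

If $P'\ne\pm P$, then $(P-P')(P+P')$ is a nonzero polynomial of degree less than $\ell$. By the Schwartz--Zippel lemma it is nonzero at $N/\ell$ or more points, and at these points $t_P\ne t_{P'}$. Hence $\|t_P-t_{P'}\|=\Omega_\ell(\sqrt N)$. Up to sign there are $\exp(\Omega_q(n^{q-1}))$ polynomials $P$, and Lemma~\ref{lem:sud}(i) completes the proof.
\end{proof}

\section{Concluding remarks and open questions}\label{sec:final}

We have not tried to optimise the exponent of the logarithm. In vector spaces it is natural to guess that the lower bound of Proposition~\ref{prop:LB} is the truth. In $\Z_N$ there are only $N^{O(k)}$ polynomial phases of the relevant degree, and we do not know whether
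\[
\GW(T_k/N)\,=\,O_k\big(\sqrt{N\log N}\big)
\]
for every $k$. A proof would have to distinguish the integers from $\F_\ell^n$.

Theorem~\ref{thm:main} gains nothing when most rows of $W$ vanish. If only $n$ rows are nonzero, one may ask whether the bound improves to $\sqrt{nM}\cdot M^{o(1)}$. This would be a strong lower bound for locally decodable codes whose queries form arithmetic progressions. Our argument does not give it, since the sparsity of the rows is lost when the centring moves to the other variable.

Theorem~\ref{thm:dev} covers only the dense case of the question in~\cite{FGSS}, and only deviations above $N^{3/2}(\log N)^{O(k)}$. Up to logarithmic factors this is the limit of Proposition~\ref{prop:mf}, since $\E\|g\|_\Psi=\Omega(N^{-1/2})$.

Finally, the proof uses the arithmetic structure in one main way: a random small box is a good sample of the whole configuration, and is also a smaller configuration of the same kind. It would be interesting to know which other regular hypergraphs satisfy a bound like that of Theorem~\ref{thm:gw}, and in particular whether every Steiner system with bounded block size, in which each pair lies in exactly one block, does so.

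\end{document}
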